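\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prob}[thm]{Problem}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\K}{{\cal K}}
\newcommand{\A}{{\cal A}}
\newcommand{\B}{{\cal B}}
\newcommand{\lr}{\leftrightarrow}
\def\proofof#1{\medskip\par\noindent{\sc Proof of #1: }}
\def\pf{\par\noindent{\sc Proof: }}
\def\ep{\qed\medskip}

\title{Failure of Mean-Field Behavior for Percolation in Three Dimensions\\
And Applications to Influences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is shown that critical bond percolation on $\Z^3$ violates the mean-field
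laws for the susceptibility and for the cluster volume by more than any power
of the logarithm. Consequently, the total influence of the connection events
falls below its tree bound by a similar factor.

Consider, for example, the expected size $\chi(p)$ of the cluster of the
origin. In high dimensions $\chi(p_c-t)$ is of order $1/t$. We prove that on
$\Z^3$, for every large $n$, there is a $t$ with $n^{1/24}\le 1/t\le n$ and
$$
\chi(p_c-t)\ge t^{-1}\exp\bigl(c(\log n)^{1/3}\bigr).
$$
The same factor is gained over $k^{-1/2}$ for the probability that the critical
cluster has at least $k$ vertices, and over $1/R$ for the probability that it
reaches distance $R$. The proof is an entropy argument, based on the left-right
symmetry of the clusters that carry a connection across a slab.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Three lower bounds}

Consider bond percolation on $\Z^d$, in which every edge is open with
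probability $p$, independently. Let $p_c$ be the critical probability, let $\K$
be the open cluster of the origin, and set $\Lambda_R=[-R,R]^d\cap\Z^d$. We
write
$$
\theta_R(p)=\P_p[0\lr\partial\Lambda_R],\qquad
\tau_p(x)=\P_p[0\lr x],\qquad
\chi(p)=\E_p|\K|=\sum_x\tau_p(x).
$$
Throughout, $c$ and $C$ denote positive absolute constants, whose values may
change from line to line.

In high dimensions percolation behaves as it does on a tree:
\begin{equation}\label{e.mf}
\chi(p_c-t)\asymp t^{-1},\qquad \P_{p_c}\bigl[|\K|\ge k\bigr]\asymp k^{-1/2};
\end{equation}
see \cite{AN,BA,HS,FH}. These are the {\bf mean-field laws}. As lower bounds
they hold in every dimension \cite{AN,AB}, the second one in an averaged form.
When $d=3$ there is a third classical lower bound,
\begin{equation}\label{e.third}
\theta_R(p_c)\ge c/R .
\end{equation}
It follows from two facts: the expected number of vertices of $\K$ on
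$\partial\Lambda_R$ is bounded below, and $\tau(x)$ is at most the square of a
one-arm probability.

All three bounds are believed to be far from the truth on $\Z^3$. Simulations
\cite{W} suggest $t^{-1.8}$, $k^{-0.19}$ and $R^{-0.48}$. We prove that none of
them is sharp, even if logarithmic corrections are allowed. Put
$$
E(n)=\exp\bigl((\log n)^{1/3}\bigr),
$$
and note that $E(n)^c$ grows faster than every power of $\log n$.

\begin{thm}\label{t.arm}
Let $d=3$. There is a $c>0$ such that for every sufficiently large $n$ there is
an $R\in[n^{1/4},n]$ with
$$
\theta_R(p_c)\ge E(n)^c/R .
$$
\end{thm}

\begin{thm}\label{t.mf}
Let $d=3$. There is a $c>0$ such that for every sufficiently large $n$ there
are $k$ and $t$, with $k$ and $1/t$ in $[n^{1/24},n]$, such that
$$
\P_{p_c}\bigl[|\K|\ge k\bigr]\ge E(n)^c\,k^{-1/2}
\qquad\hbox{and}\qquad
\chi(p_c-t)\ge E(n)^c\,t^{-1}.
$$
\end{thm}

These statements fall short of the expected truth in two ways. The gain should
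be a power of $n$, and it should hold at every scale. We prove neither.

\subsection{Influences of edges}

The {\bf total influence} $I_p(A)$ of an increasing event $A$ is the expected
number of edges that are pivotal for it. Benjamini, Kalai and Schramm
\cite{BKS} related noise sensitivity to influences. They also discussed the
critical exponents of influences for percolation, in arbitrary dimension. In
the plane, strict inequalities for such exponents go back to Kesten and Zhang
\cite{KZ}.

If an edge is pivotal for $0\lr x$, then its two ends are joined to $0$ and to
$x$ by disjoint paths. Treating these paths as independent gives the
{\bf tree bound}
$$
\sum_x I_p(0\lr x)\le 2d\,\chi(p)^2 .
$$
In high dimensions this is sharp up to a constant \cite{AN,HS}. In three
dimensions it is not.

\begin{cor}\label{c.inf}
Let $d=3$. There is a $c>0$ and a sequence of values $p\uparrow p_c$ along
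which
$$
\sum_x I_p(0\lr x)\le\chi(p)^2\,
\exp\Bigl(-c\,\bigl|\log(p_c-p)\bigr|^{1/3}\Bigr).
$$
\end{cor}

\subsection{An inequality for slabs}

The results above come from an inequality that holds in every dimension. For
$0<p<p_c$ and an integer $r\ge0$ set
$$
\sigma(r)=\sum_{x:\,0\le x_1\le r}\tau_p(x),\qquad
m(r)=\sum_x (x_1-r-1)_+\,\tau_p(x).
$$
Thus $m(r)$ is the expected number, per unit area, of connected pairs of
vertices lying on opposite sides of the slab $\{0\le x_1\le r\}$. We shall see
that $m(r)\le\chi^2$.

\begin{thm}\label{t.slab}
Let $d\ge2$ and $0<p<p_c$. Let $0\le r_0<r_1<\dots<r_N$ be integers, and set
$V=\chi(p)^2/m(r_N)$. Suppose that
\begin{equation}\label{e.sep}
V\,\sigma(r_j)\,\theta_{r_{j+1}-r_j}(p)\le\frac1{40},\qquad 0\le j<N .
\end{equation}
Then
$$
N\le110\,(1+\log V)^2 .
$$
\end{thm}

Here is the idea. Cut a long connection at the place where it enters a slab.
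The part beyond the cut looks like a cluster grown from a single vertex, up to
a density of at most $V$. This part moves to the right at every scale.

On the other hand, the piece of a cluster that crosses a slab has a left-right
symmetric law. So, about half of the time, a fresh continuation of that piece
has a definite chance of not leaving to the right. Always moving to the right
therefore costs a constant amount of relative entropy per scale, while the
total available is only $\log V$.

In three dimensions, equality in (\ref{e.third}) would make $V$ bounded, and
would provide arbitrarily many scales satisfying (\ref{e.sep}). This is the
contradiction that we quantify.

\subsection{Some related work}

Chayes and Chayes \cite{CC} and Tasaki \cite{T} showed that for $d<6$ the
critical exponents cannot all take their mean-field values. Their hyperscaling
inequalities involve the correlation length, and do not rule out the two laws
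(\ref{e.mf}). For $d=3$, these laws correspond exactly to equality in
(\ref{e.third}); see also \cite{BCKS}.

The closest earlier result known to us is due to Guo, Li and Zeng \cite{GLZ}.
They prove, for every $d\ge2$, that $R^{d/3}\theta_R(p_c)\to\infty$. They also
gain a factor $(\log R)^\alpha$, for any $\alpha<1/9$, on a set of scales of
logarithmic density one. For $d=3$, Theorem~\ref{t.arm} gains much more, but on
a smaller set of scales.

In the opposite direction, a polynomial upper bound on $\theta_R(p_c)$ has
recently been obtained in all dimensions \cite{X}. We do not use it.

Reflection symmetry has served a similar purpose in other models. Duminil-Copin
and Hammond \cite{DH} proved that the self-avoiding walk is sub-ballistic.
Duminil-Copin and Panis \cite{DP} improved the classical lower bound on the
critical Ising two-point function, using reflected currents.

The deduction of Theorem~\ref{t.mf} from Theorem~\ref{t.arm} uses two known
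devices. One is a recursion of Kozma and Nachmias \cite{KN}. The other is an
entropic comparison of two values of $p$, which goes back to Newman \cite{N}
and was developed by Dewan and Muirhead \cite{DM} and by Hutchcroft \cite{H1}.

\subsection{The structure of this paper}

In Section~\ref{s.cross} we count the clusters that carry a connection across a
slab. Theorem~\ref{t.slab} is proved in Section~\ref{s.cost}, and is applied to
three dimensions in Section~\ref{s.three}. Theorem~\ref{t.mf} and
Corollary~\ref{c.inf} are proved in Section~\ref{s.vol}. Some open problems are
collected in Section~\ref{s.prob}.

We use the van den Berg--Kesten (BK) inequality \cite{BK}: in a product
measure, the probability that several connections occur along edge-disjoint
paths is at most the product of their probabilities. We also use the fact that
$\chi(p)<\infty$ for $p<p_c$ \cite{AB,DT}.

\section{Crossing a slab}\label{s.cross}

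In this section and the next, $d\ge2$ and $p\in(0,p_c)$ are fixed, and $p$ is
dropped from the notation.

Let $S_r=\{x\in\Z^d:0\le x_1\le r\}$. An {\bf $r$-block} is a finite connected
subgraph of $S_r$. It is {\bf present} if it is a connected component of the
open subgraph of $S_r$. Conditioning on the presence of a block $B$ fixes the
states of those edges of $S_r$ that have an endpoint in $B$. All other edges
remain independent, including the edges that lead from $B$ out of the slab.

Let $B_r$ be the present $r$-block that contains the origin. Define a
probability measure $\nu$ on configurations by
$$
d\nu=\frac{|\K|}{\chi}\,d\P .
$$

A {\bf horizontal translation} is a translation that preserves $x_1$. A family
of $r$-blocks is {\bf invariant} if it is closed under horizontal translations.
We write $B^*$ and $\A^*$ for the images of a block $B$ and of a family $\A$
under the reflection $x_1\mapsto r-x_1$.

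An ordered pair of vertices $(x,y)$ {\bf traverses} a present block $B$ if
there are two edge-disjoint open paths with the following properties.
\begin{itemize}
\item The first goes from $x$ to $B$, and its last edge goes from the plane
$\{x_1=-1\}$ to the plane $\{x_1=0\}$.
\item The second goes from $y$ to $B$, and its last edge goes from the plane
$\{x_1=r+1\}$ to the plane $\{x_1=r\}$.
\item Each of them meets $B$ only in its last vertex.
\end{itemize}
Among all such pairs of paths, consider the lexicographically smallest possible
last vertex of the first path. We call it the {\bf entrance} of the traversal.
This choice commutes with horizontal translations.

Define a measure $\rho_r$ on the $r$-blocks that contain the origin by
$$
\rho_r(B)=\E\Bigl[\#\bigl\{(x,y):(x,y)\hbox{ traverses $B$ with entrance }0\bigr\}
\;;\;B_r=B\Bigr],
$$
and let $z(r)$ be its total mass. Shifting the vertex $x$, instead of the
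entrance, to the first coordinate axis gives, for every invariant family $\A$,
\begin{equation}\label{e.mtp}
\rho_r(\A)=\sum_{(x,y)}{}'\;
\E\,\#\bigl\{B\in\A:B\hbox{ is present and traversed by }(x,y)\bigr\}.
\end{equation}
Here $\sum'$ runs over one pair from each orbit of the horizontal translations.

\begin{lemma}\label{l.rho}
Let $0\le r<r'$, and let $\A$ be an invariant family of $r$-blocks.
\begin{enumerate}
\item $\rho_r(\A^*)=\rho_r(\A)$.
\item $\rho_r(B)\le\chi^2\,\nu[B_r=B]$ for every $B$. In particular,
$z(r)\le\chi^2$.
\item $z(r)\ge m(r)$.
\item For an $r'$-block $B$ containing the origin, let $\pi(B)$ be the
component of the origin in $B\cap S_r$. Then
$\rho_{r'}\{B:\pi(B)\in\A\}\le\rho_r(\A)$. In particular, $z(r')\le z(r)$.
\end{enumerate}
\end{lemma}

\pf
The reflection takes a traversal of $B$ by $(x,y)$ to a traversal of $B^*$ by
the reflection of $(y,x)$. So the first part follows from (\ref{e.mtp}).

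For the second part, condition on $B_r=B$. The two paths of a traversal use
only edges that are not fixed by this conditioning. If the entrance is $0$,
then the first path joins $x$ to $0$, and the second shows that $y\in\K$. By
the BK inequality in the conditional measure, the conditional probability of
such a traversal is at most $\tau(x)\,\P[y\in\K\mid B_r=B]$. Summing over $x$
and $y$ gives
$$
\rho_r(B)\le\chi\,\E\bigl[|\K|\,;\,B_r=B\bigr]=\chi^2\,\nu[B_r=B].
$$

For the third part, suppose that $x\lr y$, where $x_1<0$ and $y_1>r$. In the
open graph, contract every present block to a point, and take a self-avoiding
path from $x$ to $y$ in the contracted graph. On this path two blocks cannot be
consecutive. Neither can a vertex to the left of $S_r$ and a vertex to its
right. Hence some block $B$ is preceded by a vertex on the left and followed by
a vertex on the right. The parts of the path before and after $B$ visit
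different blocks, so they expand to disjoint open paths. Thus $(x,y)$ traverses
$B$. For a given $v=y-x$ there are $(v_1-r-1)_+$ admissible values of $x_1$,
and the claim follows from (\ref{e.mtp}).

For the last part, suppose that $(x,y)$ traverses a present $r'$-block $B$ with
entrance $u$. Let $B'\subset B$ be the present $r$-block containing $u$. We
claim that $(x,y)$ traverses $B'$. Keep the path from $x$ to $u$. Extend the
path from $y$ inside $B$, until it first meets $B'$. Its last edge is open and
does not belong to $B'$, so it is not an edge of $S_r$. Since
$B\subset\{x_1\ge0\}$, this edge comes from the plane $\{x_1=r+1\}$. The two
paths are still edge-disjoint, because the first contains no edge of $B$. This
proves the claim.

For fixed $(x,y)$ the map $B\mapsto B'$ is injective, because $B'\subset B$.
The shift that gave (\ref{e.mtp}) expresses $\rho_{r'}\{B:\pi(B)\in\A\}$ as
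$\sum'$ of the expected number of traversed $r'$-blocks $B$ with $B'\in\A$.
Comparison with (\ref{e.mtp}) completes the proof.
\ep

\section{The cost of a direction}\label{s.cost}

Fix integers $r\ge0$ and $s\ge1$. For a present $r$-block $B$, consider the
events
\begin{align*}
G^+&=\bigl\{B\hbox{ is connected to }\{x_1=r+s\}
\hbox{ inside }\{0\le x_1\le r+s\}\bigr\},\\
G^-&=\bigl\{B\hbox{ is connected to }\{x_1=-s\}
\hbox{ inside }\{-s\le x_1\le r\}\bigr\}.
\end{align*}
Let $\K(B)$ be the cluster of $\Z^d$ that contains $B$. Set
$$
a^\pm(B)=\frac{\E\bigl[|\K(B)|\,{\bf1}_{G^\pm}\bigm|B\hbox{ is present}\bigr]}
{\E\bigl[|\K(B)|\bigm|B\hbox{ is present}\bigr]},
$$
and define $b(B)$ in the same way, with $G^+\cap G^-$ in place of $G^\pm$.
These quantities are unchanged by horizontal translations of $B$, and they
satisfy
\begin{equation}\label{e.ab}
a^+(B^*)=a^-(B),\qquad a^+(B)+a^-(B)\le1+b(B).
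\end{equation}
From now on, $G^\pm$ refer to the block $B_r$ of the origin. Then
$$
a^+(B_r)=\nu[G^+\mid B_r],\qquad b(B_r)=\nu[G^+\cap G^-\mid B_r].
$$

The next lemma says that a block rarely extends in both directions.

\begin{lemma}\label{l.both}
$\nu[G^+\cap G^-]\le2\,\sigma(r)\,\theta_s$.
\end{lemma}

\pf
Suppose that $G^+\cap G^-$ occurs and that $y\in\K$. There are self-avoiding
open paths $\gamma^+\subset\{x_1\ge0\}$ and $\gamma^-\subset\{x_1\le r\}$ that
start at $0$ and end on the planes $\{x_1=r+s\}$ and $\{x_1=-s\}$,
respectively. Follow a self-avoiding open path from $y$ until it first meets
$\gamma^+\cup\gamma^-$, at a vertex $v$.

Assume that $v\in\gamma^-$. Let $\gamma$ be the self-avoiding path that goes
from $0$ to $v$ along $\gamma^-$, and then on to $y$. Let $w$ be the last
vertex of $\gamma^+$ that lies on $\gamma$. The vertices of $\gamma$ after $v$
are not on $\gamma^+$. Hence $w\in\gamma^+\cap\gamma^-$, and therefore
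$w\in S_r$.

We now have three edge-disjoint open paths from $w$. Two are the parts of
$\gamma$, which lead to $0$ and to $y$. The third is the rest of $\gamma^+$,
which reaches distance at least $s$ from $w$. The case $v\in\gamma^+$ is
symmetric. The BK inequality gives
$$
\E\bigl[|\K|\,;\,G^+\cap G^-\bigr]
\le2\sum_{w\in S_r}\sum_y\tau(w)\,\tau(y-w)\,\theta_s
=2\,\sigma(r)\,\chi\,\theta_s .
$$
Dividing by $\chi$ proves the lemma.
\ep

\proofof{Theorem~\ref{t.slab}}
By Lemma~\ref{l.rho},
$$
\chi^2\ge z(r_0)\ge z(r_1)\ge\dots\ge z(r_N)\ge\chi^2/V .
$$
In particular, $V\ge1$. Put $J=\lfloor10\log V\rfloor+1$ and
$M=\lfloor11\log V\rfloor+1$. We assume that $N\ge JM$ and derive a
contradiction.

Since $(11/10)^M\ge e^{M/11}>V$, there is an $i$ with $i+J\le N$ such that
\begin{equation}\label{e.flat}
z(r_i)\le\frac{11}{10}\,z(r_{i+J}).
\end{equation}
Write $z=z(r_{i+J})$, and let $Q=\rho_{r_{i+J}}/z$. This is a probability
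measure on the $r_{i+J}$-blocks that contain the origin. For such a block, and
for $i\le j\le i+J$, let $X_j$ be the component of the origin in its
intersection with $S_{r_j}$. Then $X_j$ is a function of $X_{j+1}$. We also
regard $\nu$ as a law for this sequence, by setting $X_j=B_{r_j}$.

By part 2 of Lemma~\ref{l.rho},
\begin{equation}\label{e.dom}
Q\le V\nu .
\end{equation}
Consequently, the relative entropy satisfies $D(Q\,\|\,\nu)\le\log V$.

Fix $j$ with $i\le j<i+J$. Define $G^\pm$, $a^\pm$ and $b$ with $r=r_j$ and
$s=r_{j+1}-r_j$, and consider the invariant families
$$
\A=\{B:a^+(B)\le3/4\},\qquad\B=\{B:b(B)\le1/2\}.
$$
We claim that
\begin{equation}\label{e.often}
Q[X_j\in\A]\ge\frac7{20}.
\end{equation}
Indeed, (\ref{e.dom}), Markov's inequality, Lemma~\ref{l.both} and
(\ref{e.sep}) give
$$
Q[X_j\notin\B]\le V\,\nu[X_j\notin\B]\le2V\,\nu[G^+\cap G^-]\le\frac1{10}.
$$
By (\ref{e.ab}) we have $\B\subset\A\cup\A^*$. Parts 1 and 4 of
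Lemma~\ref{l.rho} therefore show that
$$
\rho_{r_j}(\A)\ge\frac12\,\rho_{r_j}(\B)\ge\frac z2\,Q[X_j\in\B]\ge\frac9{20}\,z .
$$
Now apply part 4 to the complement of $\A$, and use (\ref{e.flat}):
$$
z\,Q[X_j\notin\A]\le z(r_j)-\rho_{r_j}(\A)
\le\Bigl(\frac{11}{10}-\frac9{20}\Bigr)z=\frac{13}{20}\,z .
$$
This is (\ref{e.often}).

The event $G^+$ says exactly that $X_{j+1}$ meets the plane
$\{x_1=r_{j+1}\}$. This holds $Q$-almost surely, since a traversed block meets
both faces of its slab. If a probability measure is supported on an event $G$,
then its relative entropy with respect to a measure $\mu$ is at least
$-\log\mu[G]$. Hence, given $X_j$,
$$
D\bigl(Q[X_{j+1}\in\cdot\mid X_j]\,\big\|\,\nu[X_{j+1}\in\cdot\mid X_j]\bigr)
\ge-\log a^+(X_j).
$$
The right side is nonnegative, and it is at least $\log(4/3)$ when
$X_j\in\A$. The chain rule for relative entropy, together with
(\ref{e.often}), gives
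$$
\log V\ge D(Q\,\|\,\nu)\ge J\cdot\frac7{20}\log\frac43>\frac J{10}.
$$
This contradicts the definition of $J$. Therefore
$N<JM\le110(1+\log V)^2$.
\ep

\section{An application to three dimensions}\label{s.three}

From now on $d=3$, and $|x|$ denotes the maximum norm. For an integer $r\ge0$
set
$$
\varphi_p(r)=p\sum_{u,v}\P_p[0\lr u\hbox{ inside }\Lambda_r],
$$
where the sum is over all pairs of neighbors $u\in\Lambda_r$ and
$v\notin\Lambda_r$. We need two classical facts; see \cite{DT}. The first is
that $\varphi_{p_c}(r)\ge1$ for every $r$. The second is the Simon--Lieb
inequality: for $x\notin\Lambda_r$,
\begin{equation}\label{e.sl}
\tau_p(x)\le p\sum_{u,v}\P_p[0\lr u\hbox{ inside }\Lambda_r]\,\tau_p(x-v).
\end{equation}

\proofof{Theorem~\ref{t.arm}}
Let $n$ be a large integer, let $A\ge\log n$, and suppose that
\begin{equation}\label{e.hyp}
\theta_R(p_c)\le A/R\qquad\hbox{for all integers }R\in[n^{1/4},n].
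\end{equation}
We shall show that $\log n\le C(\log A)^3$. For small $c$ this is false when
$A=E(n)^c$, and the theorem follows.

By continuity, there is a $p\in(0,p_c)$ with
\begin{equation}\label{e.p}
\min_{0\le r\le n}\varphi_p(r)=\frac12 .
\end{equation}
We work at this value of $p$. By monotonicity, (\ref{e.hyp}) holds there too.

We first bound $\chi$ and $\sigma$ from above. For $W\subset\Z^3$ let
$$
F(W)=\sup_y\sum_{x\in y+W}\tau(x)\le\chi<\infty .
$$
Apply (\ref{e.sl}), with an $r$ that attains the minimum in (\ref{e.p}), to the
vertices of $y+W$ outside $\Lambda_r$. Their contribution to the sum is at most
$F(W)/2$. Hence
\begin{equation}\label{e.loc}
F(W)\le2\sup_y\sum_{x\in(y+W)\cap\Lambda_n}\tau(x).
\end{equation}
If $0\lr x$, then both $0$ and $x$ are connected to distance
$\lfloor|x|/3\rfloor$, and these two events are independent. So (\ref{e.hyp})
gives
$$
\tau(x)\le CA^2|x|^{-2},\qquad 6n^{1/4}\le|x|\le n .
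$$
There are at most $Cn^{3/4}$ vertices with $|x|<6n^{1/4}$. The sum of
$|x|^{-2}$ over $\Lambda_n-\{0\}$ is at most $Cn$, and its sum over the part of
this set in any one plane $\{x_1=k\}$ is at most $C\log n$. Taking $W=\Z^3$ and
$W=S_r$ in (\ref{e.loc}), we obtain
\begin{equation}\label{e.up}
\chi\le CA^2n,\qquad\sigma(r)\le CA^3r\quad\hbox{for }r\ge n^{3/4}.
\end{equation}

Next we bound $m$ from below. Let $1\le k\le n$. Then $\varphi_p(k)\ge1/2$, and
every vertex of $\partial\Lambda_k$ has at most three neighbors outside
$\Lambda_k$. So the sum of $\tau$ over $\partial\Lambda_k$ is at least $1/6$.
By the symmetry between the six faces,
$$
\sum_{x:\,x_1=k}\tau(x)\ge\frac1{36}.
$$
It follows that $m(r)\ge cn^2$ for all $r\le n/2$. Together with (\ref{e.up}),
this gives
\begin{equation}\label{e.V}
\chi^2/m(r)\le CA^4,\qquad r\le n/2 .
\end{equation}

Let $K=\lceil C_1A^8\rceil$, where $C_1\ge2$ is a large constant, and set
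$r_j=\lceil n^{3/4}\rceil K^j$. Let $N$ be the largest integer with
$r_N\le n/2$. Then
$$
N\ge\frac{\log n}{5\log K}-1 .
$$
Put $V=\chi^2/m(r_N)$. For $j<N$ the difference $r_{j+1}-r_j$ lies in
$[n^{1/4},n]$ and is at least $Kr_j/2$. Hence (\ref{e.hyp}), (\ref{e.up}) and
(\ref{e.V}) give
$$
V\,\sigma(r_j)\,\theta_{r_{j+1}-r_j}
\le CA^4\cdot CA^3r_j\cdot\frac{2A}{Kr_j}\le\frac1{40},
$$
provided that $C_1$ is large enough. Theorem~\ref{t.slab} now shows that
$N\le C(\log A)^2$. Since $\log K\le C\log A$, we conclude that
$\log n\le C(\log A)^3$.
\ep

\begin{rem}
The proof uses the fact that an edge cannot jump over a slab. Some such
property is needed. For long-range percolation on $\Z^3$, with edge
probabilities of order $|x-y|^{-4}$, Hutchcroft \cite{H2} found that the
critical volume tail differs from $k^{-1/2}$ only by a power of $\log k$. So
Theorem~\ref{t.mf} fails for that model.
\end{rem}

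\section{Volume, susceptibility and influences}\label{s.vol}

The two lemmas in this section are versions of known results. We include
proofs, because our hypotheses hold only in a range of scales.

\begin{lemma}\label{l.rad}
Let $n$ be sufficiently large, and let $1\le A\le n^{1/30}$. Suppose that
$\P_{p_c}[|\K|\ge k]\le Ak^{-1/2}$ for all real $k\in[n^{1/12},n^2]$. Then
$\theta_R(p_c)\le CA^3/R$ for all $R\in[n^{1/4},n]$.
\end{lemma}

\pf
Consider percolation with parameter $p_c$ on a subgraph $G$ of $\Z^3$, and let
$v$ be a vertex of $G$. The {\bf $j$-th level} is the set of vertices at
distance exactly $j$ from $v$ in the open graph. Let $\Gamma(r)$ be the
supremum, over all $G$ and $v$, of the probability that the $r$-th level is
nonempty. Then $\Gamma$ is nonincreasing, and $\theta_r(p_c)\le\Gamma(r)$.

Following Kozma and Nachmias \cite{KN}, we have, for every $k>0$,
\begin{equation}\label{e.kn}
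\Gamma(3r)\le\P_{p_c}\bigl[|\K|\ge k\bigr]+\frac kr\,\Gamma(r)^2 .
\end{equation}
To see this, suppose that the cluster of $v$ has fewer than $k$ vertices. Then
some level $j\in[r,2r)$ has fewer than $k/r$ vertices. Reveal the levels one at
a time, and stop at the first such $j$. This level is nonempty with probability
at most $\Gamma(r)$. For level $3r$ to be nonempty, one of its vertices must
have a nonempty $r$-th level in the graph of unexamined edges. The conditional
probability of this is at most $(k/r)\Gamma(r)$. This proves (\ref{e.kn}).

Set $r_i=3^i\lceil n^{1/8}\rceil$, and define $y_0=r_0$ and
$y_{i+1}=6Ay_i^{2/3}$. Then
\begin{equation}\label{e.y}
y_i=(6A)^3\bigl(r_0/(6A)^3\bigr)^{(2/3)^i}.
\end{equation}
Since $(6A)^3\le r_0$, we have $1\le y_i\le r_0$.

We claim that $r_i\Gamma(r_i)\le y_i$ whenever $r_i\le n$. This is clear for
$i=0$. Assume it for $i$, and take $k=r_i^2y_i^{-4/3}$, which lies in
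$[n^{1/12},n^2]$. Then (\ref{e.kn}) gives
$\Gamma(3r_i)\le(A+1)y_i^{2/3}/r_i$, which implies the claim for $i+1$.

If $r_i\ge n^{1/4}/3$, then $i\ge c\log n$, and (\ref{e.y}) shows that
$y_i\le CA^3$. The lemma follows from the monotonicity of $\Gamma$.
\ep

\begin{lemma}\label{l.ent}
For all sufficiently large real $k$,
$$
\P_{p_c}\bigl[|\K|\ge k\bigr]\le C\,\chi(p_c-k^{-1/2})/k .
$$
\end{lemma}

\pf
Let $p=p_c-k^{-1/2}$. Explore $\K$ one edge at a time, until either at least
$k$ vertices have been found or the cluster is exhausted. At most $6|\K|$ edges
are examined. Each of them contributes at most $C(p_c-p)^2=C/k$ to the relative
entropy of the law of the exploration under $\P_p$ with respect to its law
under $\P_{p_c}$. So this relative entropy is at most $C\chi(p)/k$.

The squared Hellinger distance is bounded by the relative entropy, and the
exploration determines whether $|\K|\ge k$. Hence
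$$
\Bigl(\P_{p_c}\bigl[|\K|\ge k\bigr]^{1/2}-\P_p\bigl[|\K|\ge k\bigr]^{1/2}\Bigr)^2
\le C\chi(p)/k .
$$
By Markov's inequality, $\P_p[|\K|\ge k]\le\chi(p)/k$. The lemma follows.
\ep

\proofof{Theorem~\ref{t.mf}}
Suppose that $\P_{p_c}[|\K|\ge k]\le E(n)^ck^{-1/2}$ for all
$k\in[n^{1/24},n]$. Apply Lemma~\ref{l.rad} with $\sqrt n$ in place of $n$. We
get
$$
\theta_R(p_c)\le CE(n)^{3c}/R,\qquad n^{1/8}\le R\le\sqrt n .
$$
If $c$ is small and $n$ is large, this contradicts Theorem~\ref{t.arm}. This
proves the first assertion.

Now use the first assertion with $n^2$ in place of $n$. It gives a
$k\in[n^{1/12},n^2]$ with $\P_{p_c}[|\K|\ge k]\ge E(n)^ck^{-1/2}$. Put
$t=k^{-1/2}$, so that $1/t\in[n^{1/24},n]$. By Lemma~\ref{l.ent},
$\chi(p_c-t)\ge E(n)^c/(Ct)$. Decreasing $c$ gives the second assertion.
\ep

\proofof{Corollary~\ref{c.inf}}
By Russo's formula, $\sum_xI_p(0\lr x)=\chi'(p)$ for $p<p_c$; see \cite{AN}.
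Let $t$ be as in Theorem~\ref{t.mf}. Then
$$
\int_{p_c-t}^{p_c-t/2}\frac{\chi'(p)}{\chi(p)^2}\,dp
\le\frac1{\chi(p_c-t)}\le t\,E(n)^{-c}.
$$
So some $p$ in the range of integration satisfies
$\chi'(p)\le2E(n)^{-c}\chi(p)^2$. This $p$ satisfies
$1/(2n)\le p_c-p\le n^{-1/24}$. Letting $n\to\infty$ completes the proof.
\ep

\section{Some conjectures and problems}\label{s.prob}

\subsection{A power gain}

The natural goal is the following well-known conjecture.

\begin{conj}\label{con.pow}
On $\Z^3$ there is an $a>0$ such that $\theta_R(p_c)\ge R^{-1+a}$ and
$\chi(p_c-t)\ge t^{-1-a}$, for all large $R$ and all small $t$.
\end{conj}

Our argument loses in two places. First, consecutive scales are a factor of
about $A^8$ apart, because Lemma~\ref{l.both} is only a first-moment estimate.
Second, we use only a range of scales on which $z(r)$ is almost constant. Each
loss contributes one factor of $\log A$ to the bound $\log n\le C(\log A)^3$.
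The first loss suggests the following question.

\begin{prob}
Is there an absolute constant $K$ such that, near $p_c$ and below the
correlation length, a typical traversed $r$-block has $b(B)\le1/2$ when $s=Kr$?
\end{prob}

\subsection{Dimensions four and five}

Theorem~\ref{t.slab} is useful when $V$ is smaller than every power of the
correlation length. For $d=4,5$ the mean-field laws would make $V$ such a
power, and no contradiction results.

\begin{prob}
Prove the analogue of Theorem~\ref{t.mf} for $d=4$ and $d=5$.
\end{prob}

\subsection{Dynamical percolation}

H\"aggstr\"om, Peres and Steif \cite{HPS} showed that critical dynamical
percolation has no exceptional times if $\P_p[|\K|=\infty]\le C(p-p_c)$ for
$p>p_c$. This is one more mean-field law, and it holds in high dimensions. On
$\Z^2$ exceptional times do exist \cite{GPS}. Our results say nothing about
this law.

\begin{prob}
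Show that $\P_p[|\K|=\infty]/(p-p_c)$ is unbounded on $\Z^3$ as
$p\downarrow p_c$. Does critical dynamical percolation on $\Z^3$ have
exceptional times?
\end{prob}

\end{document}
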